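\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\INPUT}{\item[{\bf Input:}]}
\newcommand{\OUTPUT}{\item[{\bf Output:}]}

\begin{document}
\title{A Factor of Two for the Asymmetric Traveling Salesman Problem\\ on Planar and Bounded-Genus Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a 2-approximation algorithm for the asymmetric traveling salesman problem on planar digraphs, and show that the integrality gap of the Held--Karp relaxation on these graphs is exactly 2. On every fixed surface, orientable or not, we obtain a $(2+\epsilon)$-approximation.
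\end{abstract}

\section{Introduction}

We determine the integrality gap of the Held--Karp relaxation of the Asymmetric Traveling Salesman Problem (ATSP) on planar digraphs. Any fractional solution with planar support on $n$ vertices can be rounded, in deterministic polynomial time, to a tour that costs at most $2-2/n$ times as much. The planar examples of Charikar, Goemans and Karloff \cite{CGK} show that the constant 2 cannot be lowered.

The algorithm extends to all surfaces. For digraphs of Euler genus $g$ it gives a $(2+\epsilon)$-approximation, in polynomial time for fixed $g$ and $\epsilon$. This second guarantee is relative to the optimum tour, not to the relaxation.

Oveis Gharan and Saberi \cite{OS} gave the first constant factors for these classes: $22.5(1+1/n)$ in the plane and $O(\sqrt{\gamma}\log\gamma)$ for orientable genus $\gamma$. Erickson and Sidiropoulos \cite{ES} obtained $O(\log g/\log\log g)$ on all surfaces. Both results were later overtaken by algorithms for general digraphs. After the constant factor of Svensson, Tarnawski and V\'egh \cite{STV}, the ratio was reduced to $22+\epsilon$ and $17+\epsilon$ by Traub and Vygen \cite{TV,TVbook}, to less than $15$ by Vygen \cite{V}, and to about $12.26$ by Hajiaghayi and Yun \cite{HY}. As far as we know, this last number was the best approximation ratio, and the best upper bound on the gap, even for planar digraphs.

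The algorithm of \cite{OS} finds a thin spanning tree and then augments it to a tour, following Asadpour et al.\ \cite{AGMOS}. Recent manuscripts \cite{OAI} construct such trees in all graphs, with an unspecified constant. We avoid the loss in these two stages by never choosing a tree. We double the fractional solution, write it as a difference of potentials on the faces, and round the potentials without increasing the cost. The result is automatically Eulerian. It is connected if the arcs of value zero form a forest in the dual, and we maintain a fractional version of this condition throughout.

Several of our tools are known. Face potentials are classical for planar flows \cite{Hassin}, and were combined with homology on surfaces in \cite{CEN}. Iterative rounding by counting tight constraints is due to Jain \cite{Jain}; see \cite{CCK} for a recent application to feedback vertex sets. Our dynamic program borrows from work on path versions of the problem. Zenklusen \cite{Z} uses a dynamic program to compute a partly integral fractional solution. Christalla and Traub \cite{CT}, extending Feige and Singh \cite{FS}, order the strong components of the union of an optimum and a known solution. Li \cite{Li} splits such a union along distance levels and takes unions of intervals of the known solution as states. The main new ingredient here is the rounding in Section~\ref{sec:round}.

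The paper proceeds as follows. Section~\ref{sec:round} rounds a circulation whose homology class is integral, and bounds the number of components of the result. In the plane the homology condition is vacuous and there is a single component. On other surfaces we must pay for $g$ additional connections. Section~\ref{sec:local} computes a fractional solution that meets the homology condition and makes these connections cheap; it is not needed for planar graphs. Section~\ref{sec:final} derives the theorems.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,A)$ be a strongly connected loopless digraph with $n\ge2$ vertices and rational costs $c\ge0$. Write $d(u,v)$ for the distance from $u$ to $v$, and $|G|$ for the size of the input. The \emph{diameter} of $C\subseteq V$ is $\max_{u,v\in C}d(u,v)$.

For $z\in\mathbb R^A$ put $z(F)=\sum_{a\in F}z_a$ and $c(z)=\sum_a c(a)z_a$. The unit vector of an arc or vertex $i$ is $\chi_i$. The \emph{divergence} of $z$ at $v$ is $z(\delta^+(v))-z(\delta^-(v))$. A \emph{circulation} is a vector, with entries of any sign, whose divergence is zero. We use $\kappa$ for the number of connected components of a graph, ignoring directions, and $\kappa(z)$ for that of $(V,\operatorname{supp}z)$.

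A \emph{tour} is an integral circulation $z\ge0$ with $\kappa(z)=1$, or equivalently a closed walk through all vertices. ATSP asks for a cheapest tour, whose cost is $\OPT$. The Held--Karp relaxation minimizes $c(x)$ subject to
\begin{equation}\label{eq:HK}
x\ge0\text{ is a circulation},\qquad x(\delta^+(S))\ge1\quad(\emptyset\ne S\subsetneq V).
\end{equation}
We call such an $x$ \emph{feasible}. The relaxation is often written on the complete digraph with costs $d$, with the additional constraints $x(\delta^+(v))=1$. Routing a solution of that version along shortest paths gives a solution of \eqref{eq:HK} of the same cost, so our upper bounds apply to both versions.

Summing the cut constraints over the components of $G-F$ shows that a feasible $x$ satisfies
\begin{equation}\label{eq:partition}
x(F)\ge\kappa(G-F)\qquad\text{whenever }F\subseteq A\text{ and }\kappa(G-F)\ge2.
\end{equation}

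Undirected graphs may have loops and parallel edges. For an edge set $F$, let $r(F)$ be the size of a largest forest in $F$. Then $\nu(F)=|F|-r(F)$ is the dimension of the cycle space of $F$. The function $r$ is submodular.

\subsection{Surfaces and face potentials}

Assume that the underlying multigraph of $G$ is embedded, with all faces disks, in a closed surface of Euler genus $g$. There are then $|A|-n+2-g$ faces, and a sphere with $\gamma$ handles has $g=2\gamma$. If the genus is bounded, such an embedding can be found in polynomial time \cite{Mohar}. Let $G^*$ be the undirected dual, and let $F^*$ be the set of edges dual to $F\subseteq A$.

Choose a direction for the boundary walk of each face $f$. Let $\partial_f\in\mathbb Z^A$ count the forward traversals of each arc by this walk minus the backward traversals. Each $\partial_f$ is a circulation, and each arc is traversed twice in total. Let $\B$ be the real span of the vectors $\partial_f$.

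\begin{definition}
A vector is \emph{aligned} if it lies in $\mathbb Z^A+\B$.
\end{definition}

Sums of aligned vectors are aligned. Our algorithms store an aligned vector as an integral vector plus $\sum_fp_f\partial_f$, and we call $p_f$ the \emph{potential} of $f$.

Fix a spanning tree $T$ of $G$. The graph $G^*-T^*$ is connected, so we can also fix $T'\subseteq A\setminus T$ whose dual is a spanning tree of $G^*$. By Euler's formula, $R=A\setminus(T\cup T')$ has exactly $g$ arcs. This is the tree--cotree decomposition \cite{Epp}. A vector supported on $T\cup R$ is determined by its divergence and its values on $R$, and it is integral if these are.

\begin{lemma}\label{lem:top}
\begin{enumerate}
\item[(a)] Every $z\in\mathbb R^A$ is congruent modulo $\B$ to a vector $z^\circ$ supported on $T\cup R$, with $\|z^\circ\|_\infty\le3\|z\|_1$, which is integral if $z$ is. In particular, $\B$ has codimension at most $g$ in the space of circulations.
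\item[(b)] For every $F\subseteq A$, we have $\kappa(G-F)-1\le\nu(F^*)\le\kappa(G-F)-1+g$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Root the dual tree and give the root potential zero. Working away from the root, choose $p_f$ so that $z^\circ=z-\sum_fp_f\partial_f$ vanishes on the arc between $f$ and its parent. Both faces have coefficient $\pm1$ on that arc. Hence $|p_f|\le\|z\|_1$, and $p$ is integral if $z$ is. If $z$ is a circulation, $z^\circ$ is determined by its $g$ values on $R$.

(b) Work over $\mathrm{GF}(2)$. A boundary walk crosses every cut an even number of times, so the cut space of $G$ lies in the cycle space of $G^*$. Their dimensions are $n-1$ and $n-1+g$. Their subspaces of vectors supported on $F$ have dimensions $\kappa(G-F)-1$ and $\nu(F^*)$, and passing to these subspaces cannot increase the codimension.
\end{proof}

\section{Rounding a circulation}\label{sec:round}

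For an undirected graph $\Gamma=(N,E)$ with edge values $\ell\ge0$, define the \emph{deficiency}
\[
\df(\Gamma,\ell)=\max_{F\subseteq E}\bigl(\nu(F)-\tfrac12\ell(F)\bigr).
\]
It is nonnegative, since $F$ may be empty. This section is devoted to the following lemma.

\begin{lemma}\label{lem:round}
Given a rational aligned circulation $z\ge0$ and a rational $\Delta\ge0$, one can find in polynomial time an integral circulation $z'\ge0$ such that $|z'_a-z_a|<2$ for all $a\in A$, and
\[
c(z')+\Delta\,(\kappa(z')-1)\le c(z)+\Delta\,\df(G^*,z).
\]
\end{lemma}

We first describe what the algorithm maintains. It keeps a graph $\Gamma=(N,E)$, a point $p\in[0,1]^N$ and a vector $b\in\mathbb Z_{\ge0}^A$. A node $v$ is \emph{integral} if $p_v\in\{0,1\}$, and \emph{fractional} otherwise. The \emph{literals} of $v$ are the expressions $p_v$ and $1-p_v$. Each edge $e$ belongs to an arc $a(e)$ of $G$ and carries a form
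\[
\ell_e(p)=\alpha_e-\beta_e,
\]
where $\alpha_e$ is a literal of one end of $e$ and $\beta_e$ is a literal of the other end. These data define the affine map
\[
Z(p)=b+\sum_{e\in E}\ell_e(p)\,\chi_{a(e)}.
\]
There are two invariants.
\begin{itemize}
\item[(I1)] At the current point, $\ell(p)\ge0$ and $Z(p)$ is a circulation.
\item[(I2)] For each fractional node $v$, the coefficient vector of $p_v$ in $Z$ is a circulation.
\end{itemize}

To initialize, write $z$ as an integral vector plus $\sum_fp_f\partial_f$ with every $p_f\in[0,1)$, and create one node for each face. An arc $a$ with sides $f$ and $f'$, possibly equal, has value $z_a\equiv\sigma p_f+\sigma'p_{f'}\pmod 1$, where $\sigma,\sigma'\in\{\pm1\}$ are the directions of its two traversals. Thus
\[
z_a=j_a+\alpha-\beta
\]
for an integer $j_a$, a literal $\alpha$ of $f$ and a literal $\beta$ of $f'$. At a fractional face we choose the literal that reproduces the sign $\sigma$ or $\sigma'$. At an integral face we choose the literal of value zero. Both literals then have values in $[0,1)$, so $j_a\ge0$. The arc contributes to $\Gamma$ as follows.
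\begin{itemize}
\item If $j_a=0$, add an edge $ff'$ with form $\alpha-\beta$, and set $b_a=0$.
\item If $j_a=1$, add a new node $w$ with $p_w=0$, an edge $fw$ with form $\alpha-p_w$, and an edge $wf'$ with form $(1-p_w)-\beta$. Set $b_a=0$.
\item If $j_a\ge2$, add the same two edges, but give each its own copy of $w$. Set $b_a=j_a-1$.
\end{itemize}
Call the resulting graph $\Gamma_0$. We have $Z(p)=z$, and the coefficient vector of a fractional face $f$ is $\partial_f$. So both invariants hold.

Given a set $E'$ of edges of $\Gamma_0$, let $F$ consist of the arcs with $j_a\le1$ all of whose edges are in $E'$. Subdivisions and pendant edges do not affect $\nu$, so $\nu(E')=\nu(F^*)$. The total value of $E'$ is at least $z(F)$. Therefore
\begin{equation}\label{eq:init}
\df(\Gamma_0,\ell(p))\le\df(G^*,z).
\end{equation}

The point $p$ is moved by solving a linear program in variables $q\in[0,1]^N$ and $s\in\mathbb R$:
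\begin{equation}\label{eq:LP}
\begin{aligned}
\min\quad&c(Z(q))+\Delta s\\
\text{s.t.}\quad&q_v=p_v&&\text{for every integral node }v,\\
&\ell_e(q)\ge0&&\text{for every }e\in E,\\
&s+\tfrac12\textstyle\sum_{e\in F}\ell_e(q)\ge\nu(F)&&\text{for every }F\subseteq E.
\end{aligned}
\end{equation}
The feasible region contains no line and the objective is bounded below, so there is an optimal extreme point. The last constraints can be separated by submodular function minimization, so such a point can be found in polynomial time \cite{GLS}. The next lemma is where the factor 2 comes from.

\begin{lemma}\label{lem:extreme}
If $E\neq\emptyset$, then every extreme point $(q,s)$ of \eqref{eq:LP} has an edge $e$ with $\ell_e(q)\in\{0,1\}$.
\end{lemma}

\begin{proof}
Suppose that $0<\ell_e(q)<1$ for all $e$. Then every edge has an end in $X=\{v:0<q_v<1\}$, and in particular $X\ne\emptyset$. Put $y_e=1-\ell_e(q)/2$, so that
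\[
\tfrac12<y_e<1.
\]
The constraint for $F$ reads $s\ge y(F)-r(F)$. Call $F$ \emph{tight} if equality holds. Some set is tight, since otherwise $s$ could move in both directions. As $y-r$ is supermodular, the tight sets are closed under union and intersection. Let $F_0\subsetneq F_1\subsetneq\dots\subsetneq F_m$ be a maximal chain of tight sets, and put $B_i=F_i\setminus F_{i-1}$.

We claim that $m\le|X|-1$. Fix $i\ge1$, and let $r'$ be the rank function of the contraction $\Gamma/F_{i-1}$. Since $F_{i-1}$ and $F_i$ are tight,
\[
y(B)\le r'(B)\quad\text{for all }B\subseteq B_i,\qquad y(B_i)=r'(B_i).
\]
Because $y>1/2$, the inequality shows that $B_i$ has no loops or parallel edges in $\Gamma/F_{i-1}$. Because $y<1$, the equation shows that $B_i$ is not a forest there. So $B_i$ contains a cycle of length at least three in $\Gamma/F_{i-1}$. One node cannot cover all edges of this cycle. Hence at least two of its nodes are components of $(N,F_{i-1})$ that meet $X$, and $F_i$ merges them. The number of components of $(N,F_i)$ that meet $X$ therefore decreases strictly with $i$. This number lies between $1$ and $|X|$, which proves the claim.

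Now let $F$ be any tight set. Maximality of the chain gives $F_0\subseteq F\subseteq F_m$. It also forces the tight set $(F\cap F_i)\cup F_{i-1}$ to be $F_{i-1}$ or $F_i$. So $F$ is the union of $F_0$ and some of the $B_i$, and its equation follows from those of $F_0,\dots,F_m$.

These are at most $|X|$ equations in the $|X|+1$ variables $(q_v)_{v\in X}$ and $s$. No other constraint involving these variables is tight. The point can thus be moved in two opposite directions, a contradiction.
\end{proof}

Algorithm~\ref{alg:round} removes one edge of integral value in each iteration. The counter $t$ records how many independent cycles of value zero have been created.

\begin{algorithm}[ht]
\caption{Rounding the face potentials}\label{alg:round}
\begin{algorithmic}[1]
\INPUT An aligned circulation $z\ge0$ and a penalty $\Delta\ge0$.
\OUTPUT An integral circulation as in Lemma~\ref{lem:round}.
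\STATE Initialize $\Gamma,p,b$ as above, and set $t\leftarrow0$.
\WHILE{$\Gamma$ has an edge}
\STATE Find an optimal extreme point $(q,s)$ of \eqref{eq:LP}, and set $p\leftarrow q$.
\STATE Choose an edge $e$ with $\ell_e(p)\in\{0,1\}$.
\IF{$\ell_e(p)=1$}
\STATE Delete $e$ and increase $b_{a(e)}$ by one.
\ELSIF{$e$ has distinct ends $u,v$}
\STATE Use the equation $\alpha_e=\beta_e$ to eliminate $p_v$ from all forms, and contract $e$.
\ELSE
\STATE Delete the loop $e$, increase $t$ by one, and restore (I2) by Lemma~\ref{lem:loop}.
\ENDIF
\ENDWHILE
\RETURN $z'=b$.
\end{algorithmic}
\end{algorithm}

The repair after deleting a loop is what allows non-orientable surfaces.

\begin{lemma}\label{lem:loop}
Suppose that the invariants hold and that a loop $e$ of value zero at $v$ is deleted. Then literals of $v$ can be changed in polynomial time, without changing their current values, so that the invariants hold again.
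\end{lemma}

\begin{proof}
Nothing is needed if $v$ is integral or $\ell_e$ is identically zero. Otherwise $\ell_e=\pm(2p_v-1)$, so $p_v=1/2$ and the two literals of $v$ have the same value.

Each end at $v$ of an edge $e'$ contributes $\pm\chi_{a(e')}$ to the coefficient vector of $p_v$. Form an undirected multigraph on $V$ with one copy of $a(e')$ for each such end. By (I2), all its degrees are even before the deletion. Deleting $e$ removes two parallel copies, so they remain even. Choose an orientation in which every in-degree equals the out-degree. At each remaining end, choose the literal of $v$ whose contribution agrees with this orientation. The coefficient vector of $p_v$ is again a circulation. The other coefficient vectors and all current values are unchanged.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
By Lemma~\ref{lem:extreme} the edge $e$ always exists, and there are at most $2|A|$ iterations. We check that every operation preserves the invariants and does not increase
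\[
\Psi=c(Z(p))+\Delta\bigl(\df(\Gamma,\ell(p))+t\bigr).
\]

\emph{Moving $p$.} The old point, with $s$ equal to its deficiency, is feasible for \eqref{eq:LP}, so $\Psi$ does not increase. Only fractional nodes move, so $Z(p)$ remains a circulation by (I2).

The other three operations leave the value of $Z(p)$ unchanged.

\emph{Deleting an edge of value one.} Here $\alpha_e=1$ and $\beta_e=0$. Both ends are integral, so (I2) is unaffected. Deleting an edge cannot increase the deficiency.

\emph{Contracting an edge of value zero.} The substitution is $p_v=p_u$ or $p_v=1-p_u$. It turns literals into literals and makes $\ell_e$ identically zero. The ends are both integral or both fractional. In the latter case the new coefficient vector is a sum or difference of two circulations. The deficiency does not increase, because $\nu_{\Gamma/e}(F)=\nu_\Gamma(F\cup\{e\})$ and $e$ has value zero.

\emph{Deleting a loop of value zero.} The deficiency falls by exactly one and $t$ rises by one. Lemma~\ref{lem:loop} restores the invariants.

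At termination $z'=Z(p)$ is a nonnegative integral circulation, and \eqref{eq:init} gives
\[
c(z')+\Delta t\le c(z)+\Delta\,\df(G^*,z).
\]
Let $E_0$ be the set of edges removed with value zero. The contracted ones form a forest in $\Gamma_0$, and each of the other $t$ closes a cycle with this forest. Thus $\nu(E_0)=t$. Let $A_0=\{a:z'_a=0\}$. Every arc of $A_0$ has $j_a\le1$ and has all its edges in $E_0$. By Lemma~\ref{lem:top}(b),
\[
\kappa(z')-1=\kappa(G-A_0)-1\le\nu(A_0^*)\le\nu(E_0)=t.
\]

Finally, among the literals on the edges of an arc $a$, at most two are fractional at the start. The value of each stays in $[0,1]$ until its edge is removed, so it changes by less than one. The values of the other literals never change. Hence $|z'_a-z_a|<2$.
\end{proof}

\section{Localizing the fractional arcs}\label{sec:local}

We would like to apply Lemma~\ref{lem:round} to $2x$ for a feasible $x$. When $g>0$ there are two difficulties. The vector $2x$ need not be aligned, and the components of the rounded circulation may be far from each other. We deal with both by choosing $x$ more carefully.

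\begin{definition}
A feasible $x$ is \emph{$D$-local} if $d(u,v)\le D$ and $d(v,u)\le D$ for every arc $(u,v)$ on which $x$ is not an integer.
\end{definition}

\begin{lemma}\label{lem:local}
Let $Q$ be a given tour with $c(Q)>0$, let $0<\eta\le1$, and put $D=\eta\,c(Q)$. In time $|G|^{O(g+1/\eta^2)}$ one can find a feasible, aligned, $D$-local $x$ with $c(x)\le\OPT$.
\end{lemma}

The proof uses a ball-growing argument whose bound does not depend on the number of vertices.

\begin{lemma}\label{lem:balls}
Let $H$ be a digraph with nonnegative arc lengths of sum $L$, and let $D>0$. One can delete at most $9(L/D)^2$ arcs so that, within each remaining strong component, all distances are at most $D$.
\end{lemma}

\begin{proof}
We work in rounds. In a round, treat every strong component $K$ that has vertices $u,v$ with $d_K(u,v)>D$, where $d_K$ is the distance inside $K$. Let $L_K$ be the total length of its arcs, and let $S_\rho=\{w\in K:d_K(u,w)\le\rho\}$. An arc of $K$ leaves $S_\rho$ for a set of radii of measure at most its length. So for some $\rho\in[D/3,2D/3]$, at most $3L_K/D$ arcs of $K$ leave $S_\rho$. Delete them.

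Each new strong component of $K$ lies inside or outside $S_\rho$. On a shortest $u$--$v$ path in $K$, the arcs with tail in $S_\rho$ have total length at least $D/3$, and so do the arcs with head outside $S_\rho$. Hence each new component has total length at most $L_K-D/3$. There are thus at most $3L/D$ rounds, and each deletes at most $3L/D$ arcs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Number the vertices $v_1,\dots,v_n$ by their first appearance on $Q$. Put $k=\lfloor36/\eta^2\rfloor+1$, and let $\mathcal U$ be the family of unions of at most $k$ intervals of this order, including $\emptyset$.

We build an auxiliary digraph on the states $(U;u_1,\dots,u_k)$ with $U\in\mathcal U$ and $u_i\in V$. Think of $U$ as the set already served, and of $u_i$ as the position of the $i$th of $k$ pebbles. Each transition is labelled by an aligned vector and has the cost of that vector. There are two kinds.

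A \emph{step} moves one pebble along an arc $a$ of $G$ and leaves $U$ unchanged. Its label is $\chi_a$.

A \emph{sweep} goes from $(U;u_1,\dots,u_k)$ to $(U';u'_1,\dots,u'_k)$, where $U\subsetneq U'$ and $C=U'\setminus U$ has diameter at most $D$. We require that $I=\{i:u_i\in C\}$ is nonempty, that $u'_i\in C$ for $i\in I$, and that $u'_i=u_i$ for $i\notin I$. The label is a cheapest vector $h=\sum_{i\in I}h^i$ with the following properties.
\begin{enumerate}
\item[(i)] Each $h^i$ is nonnegative, is supported on arcs inside $C$, and has divergence $\chi_{u_i}-\chi_{u'_i}$.
\item[(ii)] $h(\delta^-(S))\ge1$ for every nonempty $S\subseteq C\setminus\{u_i:i\in I\}$.
\item[(iii)] $h-h^\circ\in\B$ for some integral $h^\circ$ supported on $T\cup R$ with $|h^\circ_a|\le3n^2$ for all $a\in R$.
\end{enumerate}
If there is no such vector, the sweep is omitted. The divergence of $h^\circ$ is fixed by (i), so there are at most $(6n^2+1)^g$ choices of $h^\circ$. Each choice leaves a linear program, in which (ii) is separated by minimum cuts.

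Over all $w_1,\dots,w_k\in V$, find a cheapest path from
\[
(\emptyset;w_1,w_2,\dots,w_k)\quad\text{to}\quad(V;w_2,\dots,w_k,w_1),
\]
and let $x$ be the sum of its labels. There are $n^{O(k)}$ states, so the running time is as claimed.

\emph{Every such path gives a feasible, aligned, $D$-local vector.} The labels are nonnegative and aligned, and their divergences cancel. Non-integral values occur only inside swept sets, which have diameter at most $D$. It remains to check the cuts.

Concatenate the successive positions of pebbles $1,\dots,k$. This gives a cyclic sequence in which $x$ dominates a unit flow from each position to the next. If $S$ contains some positions but not all, then $x(\delta^+(S))\ge1$. Otherwise, since $x$ is a circulation, we may complement $S$ if necessary and assume that it contains no position. The swept sets partition $V$, so $S$ meets one of them, say $C$. By (ii), the label of that sweep sends at least one unit from $C\setminus S$ into $C\cap S$. Hence $x(\delta^+(S))=x(\delta^-(S))\ge1$.

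\emph{Some such path costs at most $\OPT$.} Fix an optimal tour made of $n$ simple shortest paths, so that it has at most $n^2$ arcs. Let $H$ consist of these arcs, with multiplicity, together with the path $v_1\cdots v_n$ with lengths $d(v_i,v_{i+1})$. The total length of $H$ is at most $2c(Q)$. By Lemma~\ref{lem:balls}, we can delete at most $k-1$ arcs so that every strong component has diameter at most $D$ in $H$, and hence in $G$.

List these components as $C_1,C_2,\dots$, so that the remaining arcs between them go forward. The path $v_1\cdots v_n$ has been cut into at most $k$ subpaths, and $C_1\cup\dots\cup C_j$ meets each in an initial segment. Thus all these unions belong to $\mathcal U$.

Write the optimal tour as $W_1e_1W_2e_2\cdots W_ke_k$. Here each $W_i$ is a walk, possibly a single vertex, that uses no deleted arc, and each $e_i$ is one arc or is empty. Place pebble $i$ at the first vertex $w_i$ of $W_i$. The walk $W_i$ visits components in increasing order, so it meets each in at most one subwalk.

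For $j=1,2,\dots$, consider the walks that meet $C_j$. Advance their pebbles by steps to their first vertices in $C_j$. Then sweep $C_j$, moving these pebbles to their last vertices in $C_j$. The subwalks inside $C_j$ give vectors $h^i$ that satisfy (i). They satisfy (ii) because together they visit all of $C_j$, and (iii) by Lemma~\ref{lem:top}(a). So the sweep exists and costs no more than these subwalks. After the last sweep, take the steps $e_1,\dots,e_k$. The total cost is at most $\OPT$.
\end{proof}

\section{Tours, the integrality gap and ATSP}\label{sec:final}

For planar graphs, Lemma~\ref{lem:round} is all that is needed.

\begin{theorem}\label{thm:planar}
Given a feasible solution $x$ of the Held--Karp relaxation with planar support, one can find a tour of cost at most $(2-2/n)\,c(x)$ in deterministic polynomial time. In particular, ATSP on planar digraphs has a 2-approximation algorithm.
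\end{theorem}

\begin{proof}
Replace $G$ by the support of $x$, embedded in the sphere, and put $z=2(1-1/n)x$. Since $g=0$, Lemma~\ref{lem:top}(a) shows that $z\in\B$, so $z$ is aligned.

Let $F\subseteq A$ and $m=\kappa(G-F)$. By Lemma~\ref{lem:top}(b), $\nu(F^*)=m-1$. If $m\ge2$, then \eqref{eq:partition} and $m\le n$ give
\[
\tfrac12z(F)\ge(1-1/n)\,m\ge m-1.
\]
The bound $\frac12z(F)\ge m-1$ is trivial for $m=1$. Hence $\df(G^*,z)=0$.

Apply Lemma~\ref{lem:round} with $\Delta=c(z)+1$. The inequality $c(z')+\Delta(\kappa(z')-1)\le c(z)$ forces $\kappa(z')=1$ and $c(z')\le c(z)$.
\end{proof}

Charikar, Goemans and Karloff \cite{CGK} construct weighted digraphs on which the ratio of $\OPT$ to the Held--Karp value tends to 2. As noted in \cite{OS}, these digraphs are planar. Together with Theorem~\ref{thm:planar}, this gives the exact gap.

\begin{corollary}
The integrality gap of the Held--Karp relaxation over planar digraphs, that is, the supremum of the ratio of $\OPT$ to its value, equals 2.
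\end{corollary}

On other surfaces, we set the penalty $\Delta$ to the price of joining two components.

\begin{proposition}\label{prop:patch}
Let $x$ be feasible and $D$-local, and let $z\ge2x$ be an aligned circulation. Then a tour of cost at most $c(z)+2gD$ can be found in polynomial time.
\end{proposition}

\begin{proof}
By \eqref{eq:partition}, $\frac12z(F)\ge\kappa(G-F)-1$ for every $F\subseteq A$. So $\df(G^*,z)\le g$ by Lemma~\ref{lem:top}(b). Lemma~\ref{lem:round} with $\Delta=2D$ gives $z'$ with
\[
c(z')+2D(\kappa(z')-1)\le c(z)+2gD.
\]
Moreover, $z'_a>z_a-2\ge0$ whenever $x_a\ge1$.

If $\kappa(z')>1$, some arc $a=(u,v)$ with $x_a>0$ leaves a component of $z'$. Then $z'_a=0$, so $0<x_a<1$. Add to $z'$ a shortest path from $u$ to $v$ and one from $v$ to $u$. As $x$ is $D$-local, this costs at most $2D$, and it reduces the number of components. Repeating this yields the required tour.
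\end{proof}

\begin{theorem}\label{thm:genus}
For every $g\ge1$ and $0<\epsilon\le1$, ATSP on digraphs of Euler genus at most $g$ has a deterministic polynomial-time $(2+\epsilon)$-approximation algorithm. Given the embedding, the running time is $|G|^{O(g^2/\epsilon^2)}$.
\end{theorem}

\begin{proof}
Use the algorithm of \cite{TV} to find a tour $Q$ with $c(Q)\le23\,\OPT$. If $c(Q)=0$, return it. Otherwise apply Lemma~\ref{lem:local} with $\eta=\epsilon/(46g)$, and then Proposition~\ref{prop:patch} with $z=2x$. The tour costs at most
\[
2c(x)+2g\eta\,c(Q)\le(2+\epsilon)\,\OPT.\qedhere
\]
\end{proof}

Without the dynamic program we get an additive bound against the relaxation, in time polynomial also in the genus.

\begin{corollary}
Suppose that $G$ has diameter $D$ and is given with an embedding of Euler genus $g$. For any feasible $x$, a tour of cost at most $2c(x)+5gD$ can be found in polynomial time.
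\end{corollary}

\begin{proof}
We may lower the cost of each arc $(u,v)$ to $d(u,v)$, since its uses can be replaced by shortest paths at the end. Fix a root. Let $P_v$ and $P'_v$ be the incidence vectors of shortest paths from the root to $v$ and from $v$ to the root. Put $W_v=P_v+P'_v$, and $W_a=P_u+\chi_a+P'_v$ for $a=(u,v)$. These are closed walks of cost at most $3D$. They span the circulations, because every circulation $h$ satisfies
\[
h=\sum_ah_aW_a-\sum_vh(\delta^+(v))\,W_v.
\]
By Lemma~\ref{lem:top}(a), linear algebra gives at most $g$ of these walks, say $W^i$, and coefficients $\mu_i$ with $2x-\sum_i\mu_iW^i\in\B$. Then $z=2x+\sum_i(\lceil\mu_i\rceil-\mu_i)W^i$ is aligned and costs at most $2c(x)+3gD$. Every feasible vector is $D$-local, so Proposition~\ref{prop:patch} applies.
\end{proof}

\begin{remark}
We have not determined the integrality gap on any surface other than the sphere. Lemma~\ref{lem:local} bounds $c(x)$ by $\OPT$, and $c(x)$ may exceed the Held--Karp value. Since every digraph embeds in some surface, a gap of 2 on all surfaces would be the same as a gap of 2 for general ATSP, which remains open.
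\end{remark}

\end{document}
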